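# The sharp lifespan of slightly compressible planar flows with vorticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the two-dimensional isentropic Euler equations at Mach number $\varepsilon$, with ill-prepared data and vorticity of order one. We raise the lower bound on the lifespan from $\log\log(1/\varepsilon)$ to a power of $1/\varepsilon$. For data bounded in $H^s$ with $s>7/3$ the bound is $\varepsilon^{-1/3}$, and this is optimal. No derivative of the vorticity enters the estimates, so we also obtain existence and uniqueness for the compressible equations with merely bounded vorticity. For $s>7/3$ the incompressible limit holds for data of size $o(\varepsilon^{-1/4})$, which is again optimal, and the limiting vorticity may be unbounded.

## 1. Introduction

Fix $\gamma>1$ and put $\bar\gamma=(\gamma-1)/2$. On $\mathbb R^2$ consider

$$
\begin{aligned}
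\partial_tu_\varepsilon+u_\varepsilon\cdot\nabla u_\varepsilon+(\varepsilon^{-1}+\bar\gamma c_\varepsilon)\nabla c_\varepsilon&=0,\\
\partial_tc_\varepsilon+u_\varepsilon\cdot\nabla c_\varepsilon+(\varepsilon^{-1}+\bar\gamma c_\varepsilon)\operatorname{div}u_\varepsilon&=0 .
\end{aligned}\tag{1.1}
$$

The substitution $(u,c)(t,x)=\varepsilon(u_\varepsilon,c_\varepsilon)(\varepsilon t,x)$ turns this into the small data problem for

$$
D_tu+a\nabla c=0,\qquad D_tc+a\operatorname{div}u=0,\qquad a=1+\bar\gamma c,\quad D_t=\partial_t+u\cdot\nabla. \tag{1.2}
$$

The density is $\rho=a^{1/\bar\gamma}$ and the pressure is $\rho^\gamma/\gamma$. We write $\omega=\operatorname{curl}u$, $\mathbb Q=\nabla\Delta^{-1}\operatorname{div}$ and $\mathbb P=I-\mathbb Q$.

### Previous results

* For general data bounded in $H^s$, $s>2$, the lifespan of (1.1) is at least of order $\log\log(1/\varepsilon)$. See Dutrifoy–Hmidi [DH] and Hmidi–Sulaiman [HS], who also treat $B^2_{2,1}$. To my knowledge this is the best known bound. It reflects the possible double exponential growth of $\nabla\omega$.
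* Dutrifoy and Hmidi let the Sobolev norms grow slowly and reached Yudovich solutions in the limit. Hassainia [H] reached unbounded vorticities in weighted $BMO$ spaces. She assumes an $H^s$ bound $C(\log\frac1\varepsilon)^\alpha$ with $\alpha<1$. For vorticity bounded in $L^p\cap LBMO$ she obtains the lifespan $\log\log\log(1/\varepsilon)$.
* Power bounds are known under structural assumptions. For localized data of size $\delta$ in (1.2), the lifespan is of order $\delta^{-2}$ for rotationally symmetric flow [A] and for irrotational flow [S2]. It is at least of order $\delta^{-1-\alpha}$ when the vorticity is $O(\delta^{1+\alpha})$, $0\le\alpha\le1$; see [S2] and the account in [HY]. This last bound is one turnover time of the vorticity.
* The low regularity local theory of Zhang [Z] allows large data, but requires $\omega/\rho\in H^{3/2}$ with gradient in $L^8$.

### New results

For $s>2$ set

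$$
N_s(u,c)=\|\mathbb Qu\|_{H^s}+\|c\|_{H^s}+\|\mathbb Pu\|_{H^1}+\|\operatorname{curl}u\|_{L^\infty}\ \le\ C_s\|(u,c)\|_{H^s}.
$$

Let $\mathcal Y_T$ be the class of $(u,c)\in C([0,T];L^2)\cap L^\infty(0,T;H^1\cap L^\infty)$ with bounded vorticity and with $\nabla(\mathbb Qu,c)\in L^1(0,T;L^\infty)$.

**Theorem 1.** *Let $s>2$, $0<\beta\le\frac13$ and $\beta<\frac{s-1}4$. There are positive constants $\theta,\kappa,\delta_0,C$, depending only on $s,\beta,\gamma$, with the following property. If $N_s(u_0,c_0)\le\delta\le\delta_0$, then (1.2) has a unique solution in $\mathcal Y_T$ with these data, where*

$$T=\kappa\,\delta^{-1-\beta}.$$

*For $0\le t\le T$,*

$$
\|(u,c)(t)\|_{H^1\cap L^\infty}+\|\omega(t)\|_{L^\infty}\le C\delta,\qquad \int_0^t\|(\mathbb Qu,c)\|_{C^{1+\theta}}\,d\tau\le (t/T)^{3/4}. \tag{1.3}
$$

*If the data belong to $H^m$ for some $m>2$, with norm of any size, then $(u,c)\in C([0,T];H^m)$.*

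Thus some $\beta>1/4$ is allowed for every $s>2$, and $\beta=1/3$ is allowed for $s>7/3$. The vorticity may be discontinuous, as for a pair of opposite vortex patches.

**Theorem 2 (optimality).** *For every $s>2$ and all small $\delta$ there are data in $C_c^\infty$ with $N_s(u_0,c_0)=\|(u_0,c_0)\|_{H^s}\le\delta$ whose smooth solution has lifespan at most $C_{s,\gamma}\,\delta^{-4/3}$.*

For the incompressible limit, recall from [H] the norm

$$
\|f\|_{BMO_F}=\|f\|_{BMO}+\sup_{2B_2\subset B_1,\ r_1\le1}\frac{|f_{B_2}-f_{B_1}|}{F\big(\frac{1-\log r_2}{1-\log r_1}\big)} .
$$

Here $B_i$ is a ball of radius $r_i$, $f_B$ is the mean over $B$, and $F\ge1$ is a nondecreasing function in the class $\mathcal F$ of [H, Definition 1]. The space $LBMO$ corresponds to $F=1+\log$. Let $\mathcal K$ be the Biot–Savart kernel.

**Theorem 3.** *With $s,\beta$ as in Theorem 1, suppose that $N_s(u_{0,\varepsilon},c_{0,\varepsilon})\le N_\varepsilon$ and*

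$$T_\varepsilon:=\kappa\,\varepsilon^{-\beta}N_\varepsilon^{-1-\beta}\to\infty\qquad(\varepsilon\to0).$$

**(a)** *For small $\varepsilon$, (1.1) has a unique solution in $\mathcal Y_{T_\varepsilon}$. It keeps any $H^m$ regularity of the data, $m>2$, and*

$$\int_0^t\|(\mathbb Qu_\varepsilon,c_\varepsilon)\|_{C^{1+\theta}}\,d\tau\le(t/T_\varepsilon)^{3/4},\qquad t\le T_\varepsilon.$$

**(b)** *Let $1<p<2<p_1<\infty$. Suppose $\omega_{0,\varepsilon}\to\omega_0$ in $L^p$, with $\omega_{0,\varepsilon}$ bounded in $L^{p_1}$. Every sequence $\varepsilon\to0$ has a subsequence along which, locally uniformly in $t\ge0$,*

$$\omega_\varepsilon\to\omega\ \text{ in }L^q\quad(p\le q<p_1),\qquad \mathbb Pu_\varepsilon\to\mathcal K*\omega\ \text{ in }L^\infty .$$

*The limit is a renormalized solution of the incompressible Euler equations with datum $\omega_0$. The whole family converges if $\int_2^\infty \frac{dq}{q\|\omega_0\|_{L^q}}=\infty$.*

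**(c)** *Suppose also that $\omega_{0,\varepsilon}$ is bounded in $BMO_F$. There are $T_F\in(0,\infty]$ and a nondecreasing $\Phi:[0,T_F)\to[1,\infty)$, independent of $\varepsilon$, such that*

$$\|\omega_\varepsilon(t)\|_{L^p\cap BMO_F}\le C\Phi(t)\quad\text{whenever}\quad \Phi(t)(t/T_\varepsilon)^{3/4}\le1 .$$

*On $[0,T_F)$ the whole family converges and the limit obeys the same bound. If $\int_1^\infty\frac{dx}{xF(x)}=\infty$, then $T_F=\infty$. For $LBMO$ one has $\Phi(t)\le Ce^{Ct}$.*

Under the hypotheses of [H], the lifespan therefore improves from $\log\log\log(1/\varepsilon)$ to at least $\varepsilon^{-1/4}$. The $LBMO$ bound holds up to times of order $\log(1/\varepsilon)$.

For $s>7/3$ the condition $T_\varepsilon\to\infty$ reads $N_\varepsilon=o(\varepsilon^{-1/4})$. By Theorem 2, data of size $\varepsilon^{-1/4}$ can break down in bounded time. We do not determine the optimal exponent for $2<s\le7/3$.

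### Method

For irrotational flow, the time $\delta^{-4/3}$ comes from the $L^4_tL^\infty_x$ Strichartz estimate. With vorticity this time covers about $\delta^{-1/3}$ turnover times, so no useful bound on $\nabla\omega$ is available. Moreover, the usual energy estimate lets the sound waves grow at rate $\delta$.

We first derive an acoustic system, at the level of two derivatives, that contains no derivative of $\omega$. We then show that the cubic sound–vortex terms in its energy identity are time derivatives up to higher order errors. This follows from isotropy and from $\operatorname{div}\mathbb Pu=0$. It lowers the growth rate at frequency $\lambda$ to $\delta^2\log\lambda$, which a slow loss of regularity absorbs.

The proof draws on normal forms and modified energies [Sh, HITW], the wave–transport view of compressible flow [LS], losing estimates for log-Lipschitz coefficients [BC1, CL], and the summation of Strichartz estimates over short intervals [BC2, T].

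Besides Littlewood–Paley theory, Theorem 1 uses two standard facts [BCD, KT].

**(F1)** The system (1.2) is locally well posed in $H^m$, $m>2$. One has

$$\|(u,c)(t)\|_{H^m}\le C\|(u_0,c_0)\|_{H^m}\exp\Big(C\int_0^t\|\nabla(u,c)\|_{L^\infty}\Big),$$

and the solution continues as long as this integral is finite.

**(F2)** If $z(t)$ has Fourier support in $\{\lambda/4\le|\xi|\le4\lambda\}$, then for every interval $I\ni t_0$,

$$\|z\|_{L^4_IL^\infty}\le C\lambda^{3/4}\big(\|z(t_0)\|_{L^2}+\|(\partial_t-i|D|)z\|_{L^1_IL^2}\big).$$

## 2. The bootstrap

**Notation.** We write $\|\cdot\|_q$ for the $L^q(\mathbb R^2)$ norm and $\|\cdot\|=\|\cdot\|_2$. The letters $\lambda,\mu,\nu$ denote elements of $2^{\mathbb Z}$. Put $\langle\lambda\rangle=\max(1,\lambda)$ and $\ell_\lambda=\log(2+\lambda)$.

Let $P_{\le\lambda}$ and $P_\lambda$ be the usual radial Littlewood–Paley operators. The symbol $\varphi_\lambda$ of $P_\lambda$ is supported in $\{\lambda/2\le|\xi|\le2\lambda\}$. Set $f_1=P_{\le1}f$ and $f_\lambda=P_\lambda f$ for $\lambda\ge2$.

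A *multiplier of type $\lambda$* is an operator $M=m(D/\lambda)$ with $m$ smooth, supported in $\{1/4\le|\xi|\le4\}$, and $\|m\|_{C^4}\lesssim1$. Its kernel is $O(\lambda^2(1+\lambda|x|)^{-4})$, so

$$
\|[M,b]f\|\lesssim\min\big(\|b\|_\infty,\lambda^{-1}\|\nabla b\|_\infty\big)\|f\|. \tag{2.1}
$$

Fix

$$\sigma=\min(s-2,\tfrac12),\qquad \theta=\min\Big(\frac\sigma2,\ \frac{1+\sigma}4-\beta,\ \frac1{200}\Big)>0 .$$

For $0\le t\le T=\kappa\delta^{-1-\beta}$ define

$$
r=r(t)=\frac\theta3\Big(1+\frac tT\Big),\qquad e_\lambda(t)=\delta\langle\lambda\rangle^{-\sigma}+\delta^{5/4}\langle\lambda\rangle^{r},\qquad \|f\|_*=\sup_{\lambda\ge1}\lambda^{-r}\|f_\lambda\|.
$$

Then $\theta/3\le r\le2\theta/3$. For $\lambda\ge1$, the sequence $\lambda^{1/2}e_\lambda$ is nondecreasing, and $\lambda^{-r}e_\lambda$ is nonincreasing and at most $2\delta$.

In Sections 2–5, $(u,c)$ is an $H^\infty$ solution on $[0,t_1]$, with $t_1\le T$ and $N_s(u_0,c_0)\le\delta$. Put

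$$w=\mathbb Pu,\quad v=\mathbb Qu,\quad d=\operatorname{div}u,\quad U=(v,c),\quad A(t)=\|U(t)\|_{C^{1+\theta}}.$$

**Proposition 4.** *There are $K,\eta,\kappa,\delta_0>0$ such that, for $\delta\le\delta_0$, the bounds*

$$
\|\nabla^2U_\lambda(t)\|\le Ke_\lambda(t)\quad(\lambda\ge1,\ t\le t_1),\qquad T^{3/4}\|A\|_{L^4(0,t_1)}\le\eta \tag{B}
$$

*imply the same bounds with $K/2$ and $\eta/2$.*

We choose $K$ large, and then $\eta\le1/10$, $\kappa\le1$ and $\delta_0$ small, in that order. The constants $C$ and those in $\lesssim$ may depend on $s,\beta,\gamma,K$, but not on $\eta,\kappa,\delta$. Constants called $C_0$ are also independent of $K$. We may assume $\delta T\ge1$, and we always have $\delta^2T\le\delta^{2/3}$.

Assume (B). Then $\int_0^{t_1}A\le\eta$. The equations $D_t\log\rho=-d$ and $D_t(\omega/\rho)=0$ give $\frac12\le\rho\le2$ and $\|\omega\|_{L^2\cap L^\infty}\lesssim\delta$. The energy

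$$\int\Big(\tfrac12\rho|u|^2+\frac{R(\rho)}{\gamma-1}\Big)dx,\qquad R(\rho)=\frac{\rho^\gamma-1}\gamma-(\rho-1),$$

is conserved and is comparable to $\|(u,c)\|^2$. Hence

$$\|(u,c)\|\le C_0\delta. \tag{2.2}$$

Bernstein's inequality gives $\|\nabla U_\lambda\|_6\lesssim\delta\lambda^{r-1/3}$. Together with the Calderón–Zygmund inequality for $w$, Morrey's embedding and (1.2), this yields

$$
\|(u,c)\|_{H^1\cap W^{1,6}\cap C^{2/3}}+\|\partial_t(u,c)\|_6+\|\nabla^2U\|_*\lesssim\delta. \tag{2.3}
$$

The bound on $\omega$ gives, for $\nu\ge1$,

$$
\|w_\nu\|_{L^2\cap L^\infty}\lesssim\delta/\nu,\qquad \|w\|_\infty\lesssim\delta,\qquad\|\nabla P_{\le\nu}w\|_\infty\lesssim\delta\ell_\nu. \tag{2.4}
$$

Since $\partial_tw=-\mathbb P(\omega u^\perp)$ and $\|\omega u\|_{L^2\cap L^\infty}\lesssim\delta^2$, we also have

$$
\|\partial_tw\|\lesssim\delta^2,\qquad\|D_tP_{\le\nu}w\|_\infty\lesssim\delta^2\ell_\nu. \tag{2.5}
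$$

Finally, the growth of $r(t)$ absorbs one logarithm:

$$
\int_0^t\ell_\nu\langle\nu\rangle^{r(\tau)}d\tau\lesssim T\langle\nu\rangle^{r(t)}. \tag{2.6}
$$

## 3. An acoustic system without derivatives of the vorticity

**Lemma 5.** *Let $M$ be a multiplier of type $\lambda$, or let $M=P_{\le1}$ and $\lambda=1$.*

1. *If $j\in\{0,1\}$ and $\|f_\mu\|\le\ell_\mu^j\mu^r$ for all $\mu\ge1$, then $\|M(cf)\|\lesssim\delta\ell_\lambda^j\langle\lambda\rangle^r$.*
2. *If $b$ is a component of $U$ and $\|f_\mu\|\lesssim e_\mu$ for all $\mu\ge1$, then $\|[M,b]\nabla f\|\lesssim Ae_\lambda$.*
3. $\|M(\nabla U\otimes\nabla^2U)\|\lesssim Ae_\lambda$.
4. $\|[M,w\cdot\nabla]f\|\lesssim\delta\ell_\lambda\langle\lambda\rangle^r\|f\|_*$.
5. *If $f$ is a curl-free vector field, then $\|M(\partial_iw\cdot f)\|\lesssim\delta\ell_\lambda\langle\lambda\rangle^r\|f\|_*$.*

*Proof.* Put $\Lambda=64\langle\lambda\rangle$ and split $f=P_{\le\Lambda}f+\sum_{\mu>\Lambda}f_\mu$. In part 3 take $f=\nabla^2U$. For $\mu>\Lambda$ we have $Mf_\mu=0$, and only frequencies comparable to $\mu$ of a function $g$ contribute to $M(gf_\mu)$.

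(1) The low part is $\lesssim\|c\|_\infty\ell_\Lambda^j\Lambda^r$. By (2.3), the high part is $\lesssim\sum_{\mu>\Lambda}\delta\mu^{-2/3}\ell_\mu^j\mu^r$.

(2) By (2.1), the low part is $\lesssim A\Lambda^{-1}\sum_{1\le\mu\le\Lambda}\mu e_\mu\lesssim Ae_\lambda$. The high part is $\lesssim A\sum_{\mu>\Lambda}\mu^{-\theta}e_\mu\lesssim Ae_\lambda$.

(3) The high part is bounded as in (2). The blocks with $\lambda/64<\mu\le\Lambda$ contribute $\lesssim\|\nabla U\|_\infty e_\lambda$. If $\lambda\ge64$ there remains $P_{\le\lambda/64}\nabla^2U$, which is $O(\lambda A)$ in $L^\infty$. It pairs only with frequencies comparable to $\lambda$ of $\nabla U$, and these are $O(e_\lambda/\lambda)$ in $L^2$.

(4) Let $\|f\|_*=1$. Apply (2.1) separately to $P_{\le\Lambda}w$ and to $w-P_{\le\Lambda}w$. By (2.4), the low part is $\lesssim\delta\ell_\Lambda\Lambda^{-1}\cdot\Lambda^{1+r}$. In the high part write $w\cdot\nabla f_\mu=\operatorname{div}(wf_\mu)$. This gives the bound $\lambda\sum_{\mu>\Lambda}\delta\mu^{r-1}\lesssim\delta\Lambda^r$.

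(5) Let $\|f\|_*=1$. In the low part only $P_{\le8\Lambda}w$ contributes, which gives $\delta\ell_\Lambda\Lambda^r$. For $\mu>\Lambda$ write $f_\mu=\nabla g$ with $\|g\|\lesssim\mu^{r-1}$. Then $\partial_iw\cdot f_\mu=\operatorname{div}(g\,\partial_iw)$, and we conclude as in (4). ∎

Let $G_{ij}=\partial_iu_j$. Our unknown is $W=(V,Y)$, where

$$
\begin{aligned}
V&=-D_t\nabla c=a\nabla d+\bar\gamma d\nabla c+G\nabla c,\\
Y&=-D_td=a\Delta c+\bar\gamma|\nabla c|^2+\operatorname{tr}G^2 .
\end{aligned}\tag{3.1}
$$

By (2.3), Lemma 5(1) and (B),

$$
\|W-(\nabla d,\Delta c)\|_*\lesssim\delta^2,\qquad\|W_\lambda\|\lesssim e_\lambda,\qquad\|W\|_*\lesssim\delta. \tag{3.2}
$$

Apply $D_t$ to (3.1), using

$$D_t\nabla f=\nabla D_tf-G\nabla f,\qquad D_ta=-\bar\gamma ad,\qquad D_tG=-G^2-a\nabla^2c-\bar\gamma\nabla c\otimes\nabla c .$$

The result is

$$
\begin{aligned}
D_tV+a\nabla Y&=-a\big(2G\nabla d+2\bar\gamma d\nabla d+\bar\gamma\Delta c\,\nabla c+\nabla^2c\,\nabla c\big)+\mathcal C_1,\\
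D_tY+a\operatorname{div}V&=-a\big(3G:\nabla^2c+\bar\gamma d\Delta c+2\bar\gamma\nabla c\cdot\nabla d\big)+\mathcal C_2,
\end{aligned}
$$

where $\mathcal C=(\mathcal C_1,\mathcal C_2)$ is a homogeneous cubic polynomial in $(\nabla u,\nabla c)$. Substitute $u=w+v$ in $G$, and put $\mathcal LW=(\nabla Y,\operatorname{div}V)$. Then

$$
D_tW+a\mathcal LW=-B+E,\qquad B=\Big(2(\partial_iw\cdot\nabla d)_{i=1,2},\ \ 3\sum_i\partial_iw\cdot\nabla\partial_ic\Big). \tag{3.3}
$$

Here $E=-\bar\gamma cB+a\mathcal N+\mathcal C$, and $\mathcal N$ is linear in $\nabla U\otimes\nabla^2U$ with constant coefficients. By (2.3), $\|\mathcal C\|\lesssim\delta^3$. Parts 5, 3 and 1 of Lemma 5 therefore give, for $M$ of type $\lambda$,

$$
\|MB\|\lesssim\delta^2\ell_\lambda\langle\lambda\rangle^r,\qquad\|ME\|\lesssim Ae_\lambda+\delta^3\ell_\lambda\langle\lambda\rangle^r .
$$

Commuting $M$ through (3.3) and using Lemma 5(2), we get

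$$
(D_t+a\mathcal L)MW=-[M,w\cdot\nabla]W-MB+O_{L^2}\big(Ae_\lambda+\delta^3\ell_\lambda\langle\lambda\rangle^r\big). \tag{3.4}
$$

Set $X=|D|^{-1}\operatorname{div}V$. We apply (3.4) to $M$ and to $M|D|^{-1}\partial_j$, and bound the commutator by Lemma 5(4). This gives, for every $\lambda\in2^{\mathbb Z}$,

$$
\|D_tMY+a|D|MX\|+\|D_tMX-a|D|MY\|\lesssim\delta\langle\lambda\rangle^r(A+\delta\ell_\lambda). \tag{3.5}
$$

## 4. The energy estimate

The next lemma provides the gain over the turnover time.

**Lemma 6.** *Let $f$ be $X$ or $Y$. Let $F=Mf$ and $H=M'f$, where $M$ and $M'$ have types $\lambda$ and $\mu$. With $\nu=\max(\lambda,\mu,1)$,*

$$
\Big|\int_0^t\!\!\int w\,(F\Delta H-H\Delta F)\,dx\,d\tau\Big|\lesssim\delta^{8/3}\,\nu\,(\langle\lambda\rangle\langle\mu\rangle)^{r(t)} .
$$

*Proof.* By Fourier support we may replace $w$ by $\tilde w=P_{\le8\nu}w$. Put $f'=|D|Y$ if $f=X$, and $f'=-|D|X$ if $f=Y$. Let $F'=Mf'$ and $H'=M'f'$. Applying (3.5) to $M$ and to $\lambda^{-1}|D|M$ gives

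$$
\|D_tF-aF'\|+\lambda^{-1}\|D_tF'-a\Delta F\|\lesssim\delta\langle\lambda\rangle^r(A+\delta\ell_\lambda).
$$

Also $\|F\|+\lambda^{-1}\|(F',\nabla F)\|\lesssim\delta\langle\lambda\rangle^r$. The same bounds hold for $H$, with $\mu$ in place of $\lambda$.

Let $J=FH'-F'H$ and $S(t)=\delta^2\nu(\langle\lambda\rangle\langle\mu\rangle)^{r(t)}$. The terms $aF'H'$ cancel in $D_tJ$. Hence

$$
\|J\|_1+\|F\nabla H-H\nabla F\|_1\lesssim S,\qquad \|D_tJ-a(F\Delta H-H\Delta F)\|_1\lesssim(A+\delta\ell_\nu)S .
$$

We use the two identities

$$
\frac d{dt}\int\tilde wJ=\int\tilde w\,D_tJ+\int(D_t\tilde w+d\,\tilde w)J,
$$

$$
\int c\tilde w_j(F\Delta H-H\Delta F)=-\int\nabla(c\tilde w_j)\cdot(F\nabla H-H\nabla F).
$$

By (2.3)–(2.5), both $D_t\tilde w+d\,\tilde w$ and $\nabla(c\tilde w)$ are $O(\delta A+\delta^2\ell_\nu)$ in $L^\infty$. Since $a=1+\bar\gamma c$, it follows that

$$
\int\tilde w(F\Delta H-H\Delta F)=\frac d{dt}\int\tilde wJ+O\big((\delta A+\delta^2\ell_\nu)S\big).
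$$

Integrate in time and use (2.6). The result is $O((\delta+\delta^2T)S(t))=O(\delta^{2/3}S(t))$. ∎

**Lemma 7.** *For $\lambda\ge2$ and $t\le t_1$,*

$$
\|W_\lambda(t)\|^2\le\|W_\lambda(0)\|^2+C\eta\,e_\lambda(t)^2+C\delta^{8/3}\log(1/\delta)\,\lambda^{2r(t)} .
$$

*Proof.* **Step 1: reduction to a cubic term.** Take $M=P_\lambda$ in (3.4) and pair with $W_\lambda$. After integration by parts, $\langle(u\cdot\nabla+a\mathcal L)W_\lambda,W_\lambda\rangle$ involves only the coefficients $d$ and $\nabla a$. It is therefore $O(Ae_\lambda^2)$, and

$$
\frac12\frac d{dt}\|W_\lambda\|^2=-\langle[P_\lambda,w\cdot\nabla]W+B_\lambda,W_\lambda\rangle+O(Ae_\lambda^2+\delta^4\ell_\lambda\lambda^{2r}). \tag{4.1}
$$

By (B) and (2.6), the time integral of the error term is acceptable.

Let $\tilde V=\mathbb QV=-\nabla|D|^{-1}X$ and $\tilde W=(\tilde V,Y)$. By (3.2),

$$
\|V-\tilde V\|_*+\|\nabla d-\tilde V\|_*+\|\nabla^2c-\nabla^2\Delta^{-1}Y\|_*\lesssim\delta^2 .
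$$

Define $\tilde B$ by replacing $\nabla d$ with $\tilde V$, and $\nabla\partial_ic$ with $\nabla\partial_i\Delta^{-1}Y$, in the formula for $B$. These four fields are curl-free. By Lemma 5(4) and (5), replacing $(W,B)$ by $(\tilde W,\tilde B)$ on the right of (4.1) costs $O(\delta^4\ell_\lambda\lambda^{2r})$.

Since $\langle w\cdot\nabla\tilde W_\lambda,\tilde W_\lambda\rangle=0$, it remains to bound the time integral of

$$I=\langle w\cdot\nabla\tilde W+\tilde B,\ P_\lambda^2\tilde W\rangle .$$

**Step 2: the symbols.** Define

$$
\mathcal T[n](f)=(2\pi)^{-4}\iint i\big(\hat w(-\xi-\zeta)\cdot\zeta\big)\,n(\xi,\zeta)\,\hat f(\xi)\hat f(\zeta)\,d\xi\,d\zeta .
$$

Then $I=\mathcal T[\varphi_\lambda(\xi)^2n_X](X)+\mathcal T[\varphi_\lambda(\xi)^2n_Y](Y)$, where

$$
n_X=\frac{-\xi\cdot\zeta+2\,\xi\cdot(\xi+\zeta)}{|\xi||\zeta|},\qquad n_Y=1-\frac{3\,\zeta\cdot(\xi+\zeta)}{|\zeta|^2}.
$$

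There are no mixed terms in $X$ and $Y$. Because $\operatorname{div}w=0$,

$$
\hat w(-\xi-\zeta)\cdot\zeta=-\hat w(-\xi-\zeta)\cdot\xi. \tag{4.2}
$$

Fix $f\in\{X,Y\}$. For $\mu\in2^{\mathbb Z}$ put $n_\mu=\varphi_\lambda(\xi)^2\varphi_\mu(\zeta)\,n_f$ and $\mathcal T_\mu=\mathcal T[n_\mu](f)$. We claim that $\mathcal T_\mu$ is a sum of boundedly many terms

$$
\frac{\lambda}{\max(\lambda,\mu)^2}\iint\hat w(-\xi-\zeta)\cdot b\Big(\frac\xi{\lambda'},\frac\zeta{\mu'}\Big)\,(|\xi|^2-|\zeta|^2)\,\hat f(\xi)\hat f(\zeta)\,d\xi\,d\zeta. \tag{4.3}
$$

Here $\lambda'\sim\lambda$ and $\mu'\sim\mu$. The function $b$ is smooth, $\mathbb C^2$-valued and supported in $\{\frac12\le|\xi|,|\zeta|\le2\}$, and each of its derivatives is bounded uniformly in $\lambda,\mu$.

If $\mu\le\lambda/8$, then $\zeta n_\mu=O(\lambda)$ and $(|\xi|^2-|\zeta|^2)^{-1}=O(\lambda^{-2})$ on the support. These bounds persist under $\lambda\nabla_\xi$ and $\mu\nabla_\zeta$, which gives (4.3).

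If $\mu\ge8\lambda$, apply (4.2) first. Then argue in the same way with $\xi n_\mu=O(\lambda)$ and $(|\xi|^2-|\zeta|^2)^{-1}=O(\mu^{-2})$.

If $\lambda/4\le\mu\le4\lambda$, exchange $\xi$ and $\zeta$ and use (4.2). This lets us replace $n_\mu$ by

$$\tfrac12\big(n_\mu(\xi,\zeta)-n_\mu(\zeta,\xi)\big).$$

The symbol $n_\mu$ depends only on $|\xi|$, $|\zeta|$ and $\xi\cdot\zeta$, so this difference vanishes on $|\xi|=|\zeta|$. It is therefore $|\xi|^2-|\zeta|^2$ times a smooth function supported in $\{\lambda/8\le|\xi|,|\zeta|\le8\lambda\}$. After rescaling by $\lambda$ there are only finitely many such functions. A dyadic partition in each variable gives (4.3).

**Step 3: summation.** Expand $b$ in a Fourier series on $[-2\pi,2\pi]^4$ and multiply by annular cutoffs. This gives

$$b(\xi,\zeta)=\sum_kb_k\,m_k(\xi)m_k'(\zeta),\qquad\sum_k|b_k|\lesssim1,$$

with $m_k,m_k'$ supported in $\{1/4\le|\cdot|\le4\}$ and bounded in $C^4$. The bilinear expression $F\Delta H-H\Delta F$ has symbol $|\xi|^2-|\zeta|^2$. So Lemma 6 applies to each term, and

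$$
\sum_{\mu\ge\delta}\Big|\int_0^t\mathcal T_\mu\,d\tau\Big|\lesssim\delta^{8/3}\sum_{\mu\ge\delta}\frac{\lambda}{\max(\lambda,\mu)}(\lambda\langle\mu\rangle)^{r(t)}\lesssim\delta^{8/3}\log(1/\delta)\,\lambda^{2r(t)} .
$$

For $\mu<\delta$, separate variables directly in $\zeta n_\mu=O(\lambda)$. Only frequencies comparable to $\lambda$ of $w$ contribute. Put the factor of frequency $\mu$ in $L^\infty$ and the other two in $L^2$. This gives

$$|\mathcal T_\mu|\lesssim\lambda\cdot(\delta/\lambda)\cdot\delta\lambda^r\cdot\mu\delta .$$

After summation and time integration these terms contribute $O(\delta^4T\lambda^{r(t)})$, which is acceptable. ∎

We can now improve the first bound in (B). Since $v$ is a gradient, $\|\nabla^2U_\lambda\|\le C_0\|(\nabla d,\Delta c)_\lambda\|$. By (3.2),

$$\|W_\lambda(0)\|\le C_0\delta\lambda^{-\sigma}+C\delta^2\lambda^{r(0)}.$$

Lemma 7, (3.2) and $e_\lambda\ge\delta^{5/4}\lambda^r$ then give, for $\lambda\ge2$,

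$$
\|\nabla^2U_\lambda(t)\|\le\Big(C_0+C\eta^{1/2}+C\delta^{1/12}\sqrt{\log(1/\delta)}\Big)e_\lambda(t).
$$

For $\lambda=1$ this follows from (2.2). Take $K=4C_0$, and then $\eta$ and $\delta_0$ small. The first bound in (B) now holds with $K/2$.

## 5. The dispersive estimate

All time norms in this section are over $[0,t_1]$ unless indicated. We use (F2) in the following form. Suppose $\|z\|_{L^\infty L^2}\lesssim E_0$ and $\|(\partial_t-i|D|)z\|_{L^1L^2}\lesssim NE_0$ with $N\ge1$. Then

$$
\|z\|_{L^4L^\infty}\lesssim\lambda^{3/4}N^{1/4}E_0. \tag{5.1}
$$

Indeed, split $[0,t_1]$ into $\lceil N\rceil$ intervals carrying equal shares of the source, and sum fourth powers.

Let $\pi=-\Delta^{-1}\partial_i\partial_j(w_iw_j)$, so that $\Delta\pi=-\partial_iw_j\partial_jw_i$. By (2.3)–(2.5), $\|\pi\|+\|\Delta\pi\|_{L^2\cap L^3}\lesssim\delta^2$, and

$$
\|\pi\|_{H^2\cap C^{1+\theta}}\lesssim\delta^2,\qquad\|\partial_t\pi\|\lesssim\delta^3. \tag{5.2}
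$$

Set $\Gamma=c-\pi+i|D|^{-1}d$ and $Z=Y+iX$. We claim that

$$
A\lesssim\delta^2+\sum_{\lambda\le\delta^{-1/4}}\langle\lambda\rangle^{1+\theta}\|P_\lambda\Gamma\|_\infty+\sum_{\lambda>\delta^{-1/4}}\lambda^{\theta-1}\|Z_\lambda\|_\infty. \tag{5.3}
$$

Recall that $A\sim\sup_{\lambda\ge1}\lambda^{1+\theta}\|U_\lambda\|_\infty$. For $\lambda\le\delta^{-1/4}$ use $c=\pi+\operatorname{Re}\Gamma$ and $v=-\nabla|D|^{-1}\operatorname{Im}\Gamma$. For larger $\lambda$, (3.1) and (2.3) give

$$
\Delta U=(\nabla d,\Delta c)=\tilde W-\bar\gamma\big(\nabla(cd),\operatorname{div}(c\nabla c)\big)+O_{L^3}(\delta^2).
$$

Hence

$$
\lambda^{1+\theta}\|U_\lambda\|_\infty\lesssim\lambda^{\theta-1}\|Z_\lambda\|_\infty+\|c\nabla U\|_{C^\theta}+\lambda^{\theta-1/3}\delta^2 .
$$

The middle term is $O(\delta A)$ and can be absorbed. This proves (5.3).

We now estimate each term of (5.3) in the norm $T^{3/4}\|\cdot\|_{L^4_t}$. The constant term contributes at most $\delta^2T\le\delta^{2/3}$.

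### Low frequencies: $\lambda\le\delta^{-1/4}$

We have $\operatorname{div}(w\cdot\nabla w)=-\Delta\pi$ and $\operatorname{div}(v\cdot\nabla w)=\operatorname{div}(w\cdot\nabla v-wd)$. So (1.2) gives

$$
(\partial_t-i|D|)\Gamma=-\partial_t\pi-u\cdot\nabla c-\bar\gamma cd-i|D|^{-1}\operatorname{div}\big((u+w)\cdot\nabla v-wd+\bar\gamma c\nabla c\big).
$$

By (2.2) and (5.2), the right side is $O(\delta^3+\delta A)$ in $L^2$. It is therefore $O(\delta)$ in $L^1L^2$.

For $\lambda\le1$, (F2) gives $\|P_\lambda\Gamma\|_{L^4L^\infty}\lesssim\delta\lambda^{3/4}$.

For $2\le\lambda\le\delta^{-1/4}$ we have $e_\lambda\lesssim\delta\lambda^{-\sigma}$, so $\|\Gamma_\lambda\|\lesssim\delta\lambda^{-2-\sigma}$. Then (5.1) with $N=\lambda^{2+\sigma}$ gives

$$\lambda^{1+\theta}\|\Gamma_\lambda\|_{L^4L^\infty}\lesssim\delta\lambda^{\theta+(1-3\sigma)/4}.$$

Throughout the low range,

$$T^{3/4}\delta=\kappa^{3/4}\delta^{(1-3\beta)/4}\le\kappa^{3/4}\langle\lambda\rangle^{-(1-3\beta)}.$$

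The resulting exponent of $\lambda\ge2$ is

$$\theta+\frac{1-3\sigma}4-(1-3\beta)=\theta-3\Big(\frac{1+\sigma}4-\beta\Big)\le-2\theta .$$

So the low frequencies contribute $O(\kappa^{3/4})$.

### Intermediate frequencies: $\delta^{-1/4}<\lambda\le\delta^{-10}$

For all $\lambda\ge2$, (3.2) and (3.5) give

$$
\|Z_\lambda\|\lesssim\bar e_\lambda:=\delta\lambda^{-\sigma}+\delta^{5/4}\lambda^\theta,\qquad\|(D_t-ia|D|)Z_\lambda\|\lesssim\delta\lambda^\theta(A+\delta). \tag{5.4}
$$

We have $\|(u,c)\|_\infty\lesssim\delta$, $\delta T\ge1$ and $\delta\lambda^\theta\le\lambda\bar e_\lambda$. It follows that

$$\|(\partial_t-i|D|)Z_\lambda\|_{L^1L^2}\lesssim\delta T\lambda\,\bar e_\lambda .$$

By (5.1) with $N=\delta T\lambda$,

$$T^{3/4}\lambda^{\theta-1}\|Z_\lambda\|_{L^4L^\infty}\lesssim T\delta^{1/4}\lambda^\theta\bar e_\lambda .$$

The sum over the intermediate range is at most a constant times

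$$T\delta^{5/4+(\sigma-\theta)/4}+T\delta^{3/2-20\theta}\le\delta^{3\theta/4}+\delta^{1/15}.$$

### High frequencies: $\lambda>\delta^{-10}$

Here we freeze the coefficients on cubes of side $h=\lambda^{-2/3}$. Comparing $(u,c)$ with $P_{\le\mu}(u,c)$ and using (2.3), we find

$$\|(u,c)(t)-(u,c)(t')\|_\infty\lesssim\mu^{-2/3}+|t-t'|\mu^{1/3}.$$

Take $\mu\sim|t-t'|^{-1}$. Thus $(u,a)$ is uniformly bounded in $C^{2/3}_{t,x}$, and hence in $C^{1/2}_{t,x}$.

Choose a Schwartz function $\phi$ with $|\phi|\ge1$ on $[0,1]^2$ and with $\hat\phi$ supported in the unit ball. Put $\phi_k(x)=\phi(x/h-k)$ for $k\in\mathbb Z^2$. Let $z=Z_\lambda$. Each $\phi_kz$ has frequencies in $[\lambda/3,3\lambda]$.

Let $I\subset[0,t_1]$ be an interval of length at most $h$, with left endpoint $t_I$. Put $(u^k,a^k)=(u,a)(t_I,hk)$ and

$$L_k=\partial_t+u^k\cdot\nabla-ia^k|D| .$$

After a Galilean change of variables and a rescaling of time, (F2) holds for $L_k$, uniformly in $k$. We compute

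$$
\begin{aligned}
L_k(\phi_kz)={}&\phi_k(D_t-ia|D|)z+\phi_k\big((u^k-u)\cdot\nabla-i(a^k-a)|D|\big)z\\
&+(u^k\cdot\nabla\phi_k)z-ia^k[|D|,\phi_k]z .
\end{aligned}
$$

For $t\in I$,

$$
\sum_k|\phi_k|^2\,|(u^k-u,a^k-a)|^2\lesssim h,\qquad\sum_k\big(|\phi_k|^2+h^2|\nabla\phi_k|^2\big)\lesssim1 .
$$

In the commutator we may replace $|D|$ by $\lambda M$ with $M$ of type $\lambda$. The kernel proof of (2.1) applies to the $\ell^2$-valued Lipschitz function $(\phi_k)_k$. So the commutator is $O(h^{-1}\|z\|)$ in $\ell^2_kL^2_x$. Since $h^{1/2}\lambda=h^{-1}$, (5.4) yields

$$
\Big(\sum_k\|L_k(\phi_kz)\|^2\Big)^{1/2}\lesssim\delta\lambda^\theta(A+h^{-1}).
$$

The integral of the right side over $I$ is $O(\delta\lambda^\theta)$. Now use $\|z\|_\infty\le\sup_k\|\phi_kz\|_\infty$, the embedding $\ell^2\subset\ell^4$, (F2) and Minkowski's inequality. We obtain

$$
\|z\|_{L^4_IL^\infty}\le\Big(\sum_k\|\phi_kz\|_{L^4_IL^\infty}^2\Big)^{1/2}\lesssim\delta\lambda^{3/4+\theta}.
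$$

Summing fourth powers over $O(T/h)$ intervals gives

$$T^{3/4}\lambda^{\theta-1}\|Z_\lambda\|_{L^4L^\infty}\lesssim\delta T\lambda^{2\theta-1/12}.$$

The sum over $\lambda>\delta^{-10}$ is $O(\delta^{2/5})$.

Altogether,

$$T^{3/4}\|A\|_{L^4}\lesssim\kappa^{3/4}+\delta^{3\theta/4}.$$

This is at most $\eta/2$ if $\kappa$, and then $\delta_0$, are small. Proposition 4 is proved. ∎

## 6. Proof of Theorem 1

**Smooth data.** Let the data be in $H^\infty$, with maximal existence time $T^*$. The bounds (B) hold for small $t_1$, and the quantities in them depend continuously on $t_1$. By Proposition 4 they hold for all $t_1\le T$ with $t_1<T^*$. They imply (1.3) on the same interval.

For $m>2$, (2.4) and Bernstein's inequality give

$$
\|\nabla(u,c)\|_\infty\le CA+C_m\delta\log\big(e+\|(u,c)\|_{H^m}/\delta\big).
$$

By (F1) and Gronwall's lemma, the $H^m$ norm is bounded on this interval in terms of $m$, $\delta$ and its initial value. Hence $T^*>T$.

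**Uniqueness and stability.** We follow Yudovich [Y1]. Let $\Psi^1,\Psi^2\in\mathcal Y_T$ be solutions and put $y=\|\Psi^1-\Psi^2\|^2$. The system (1.2) is symmetric hyperbolic, with coefficients affine in the unknown. Also $\|\nabla\mathbb Pu\|_q\lesssim q\|\omega\|_{L^2\cap L^\infty}$ for $q\ge2$. Therefore

$$
y'\le C\int\big(|\nabla\Psi^1|+|\nabla\Psi^2|\big)|\Psi^1-\Psi^2|^2\le b(t)\,y+Cq\,y^{1-1/q}.
$$

Here $\|b\|_{L^1}$ and $C$ are controlled by the $\mathcal Y_T$ bounds of the two solutions. When $0<y\le e^{-2}$, the choice $q=\log(1/y)$ gives

$$y'\le(b+C)\,y\log(1/y).$$

Osgood's lemma yields uniqueness. It also shows that $\sup_{[0,T]}y\to0$ as $y(0)\to0$, uniformly on bounded subsets of $\mathcal Y_T$.

**General data.** Mollify the data, which does not increase $N_s$. The resulting smooth solutions exist on $[0,T]$, satisfy (1.3), and are Cauchy in $C([0,T];L^2)$. Their limit solves (1.2) and satisfies (1.3) by lower semicontinuity.

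If the data are in $H^m$, the approximations are bounded in $L^\infty(0,T;H^m)$, and so is the limit. By uniqueness the local solution from (F1) agrees with the limit. It therefore extends to $[0,T]$. ∎

## 7. Proof of Theorem 2

We apply the averaging method of Sideris [S1] and Rammaha [R] to an almost planar wave, with an exponential test function as in [YZ].

Fix a nonzero $\chi\ge0$ in $C_c^\infty((-1,0)\times(-1,1))$. For small $\alpha>0$ and $L\ge1$ take

$$c_0=0,\qquad u_0=-\alpha\nabla\big(\chi(x_1,x_2/L)\big).$$

Then $N_s(u_0,c_0)=\|u_0\|_{H^s}\le C_s\alpha L^{1/2}$.

Suppose the smooth solution exists on $[0,L^2]$. By finite propagation speed [S1], $(u,\rho-1)$ is supported in the set $\Omega_t$ of points within distance $t$ of $[-1,0]\times[-L,L]$. On $\Omega_t$ we have $x_1\le t$ and $|x_2|\le L+\sqrt{2t(t-x_1)}$. With $\psi=e^{x_1-t}$, this gives

$$\int_{\Omega_t}\psi\,dx\le2L+\sqrt{2\pi t}\le5L .$$

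Let $m(t)=\int(\rho-1)\psi$ and $j(t)=\int\rho u_1\psi$. The conservation laws for mass and momentum give

$$m'=j-m,\qquad j'=m-j+\int\big(\rho u_1^2+R(\rho)\big)\psi .$$

The function $R$ is convex and nonnegative, with $R(1)=0$. By Jensen's inequality, $y=m/(5L)$ satisfies

$$y''+2y'\ge R(1+y),\qquad y(0)=0,\qquad y'(0)=k\alpha,$$

where $k=\frac15\int\chi e^{x_1}dx>0$. Hence $y'\ge k\alpha e^{-2t}$. So $y$ is increasing and $y(1)\ge k\alpha/3$.

Suppose $y(t_0)\ge b>0$. Then $y'(t_0+\tau)\ge\frac12(1-e^{-2\tau})R(1+b)$. So $y$ reaches $2b$ within a further time

$$C\left(\frac b{R(1+b)}+\Big(\frac b{R(1+b)}\Big)^{1/2}\right).$$

We have $R(1+b)\gtrsim b^2$ for $b\le1$, and $R(1+b)\gtrsim b^\gamma$ for $b\ge1$. Sum these times over $b=2^nk\alpha/3$, $n\ge0$. It follows that $y$ becomes infinite before time $C_1/\alpha$, provided $L^2\ge C_1/\alpha$. The constant $C_1$ is independent of $\alpha$ and $L$.

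Choose $L^2=C_1/\alpha$. Then we have a contradiction, so the lifespan is at most $C_1/\alpha$. Moreover $\|u_0\|_{H^s}\le C\alpha^{3/4}$. Taking $\alpha=(\delta/C)^{4/3}$ proves the theorem. ∎

## 8. Proof of Theorem 3

**(a)** Apply Theorem 1 with $\delta=\varepsilon N_\varepsilon$ and rescale. This is allowed because $\delta^{1+\beta}=\kappa\varepsilon/T_\varepsilon\to0$.

**(b)** Fix a bounded time interval. The equation $\partial_t\omega_\varepsilon+\operatorname{div}(u_\varepsilon\omega_\varepsilon)=0$ and part (a) give

$$
\|\omega_\varepsilon(t)\|_q\le\exp\big(C(t/T_\varepsilon)^{3/4}\big)\|\omega_{0,\varepsilon}\|_q. \tag{8.1}
$$

For rough data this follows from the approximation in Section 6.

Thus $\omega_\varepsilon$ is bounded in $L^p\cap L^{p_1}$. Consequently $w_\varepsilon=\mathbb Pu_\varepsilon=\mathcal K*\omega_\varepsilon$ is bounded in $L^\infty$, and its gradient is bounded in $L^p\cap L^{p_1}$. Since $\mathbb Qu_\varepsilon\to0$ in $L^1_tL^\infty$, the derivative $\partial_t\omega_\varepsilon$ is bounded in $L^\infty_tW^{-1,p}$ up to a term that tends to zero in $L^1_tW^{-1,p}$.

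By Arzelà–Ascoli, along a subsequence $\omega_\varepsilon(t)\rightharpoonup\omega(t)$ in $L^p\cap L^{p_1}$, uniformly in $t$. Also $w_\varepsilon\to w=\mathcal K*\omega$ locally uniformly. Hence $\partial_t\omega+\operatorname{div}(w\omega)=0$.

The field $w$ is bounded and divergence-free, and $\nabla w,\omega\in L^\infty_tL^2$. By DiPerna–Lions [DL], such a solution $\omega$ is renormalized, belongs to $C_tL^p$, and conserves all Lebesgue norms.

If $t_\varepsilon\to t$, then $\omega_\varepsilon(t_\varepsilon)\rightharpoonup\omega(t)$, while (8.1) gives $\limsup\|\omega_\varepsilon(t_\varepsilon)\|_p\le\|\omega(t)\|_p$. By uniform convexity the convergence is strong in $L^p$, and it is therefore uniform in $t$. Interpolation gives convergence in $L^q$ for $p\le q<p_1$. The Biot–Savart law then gives $w_\varepsilon\to w$ in $L^\infty$. A diagonal argument covers all time intervals.

Finally let $w^1,w^2$ be two limits. They have the same data and $\partial_tw^i\in L^\infty_tL^2$, so $y=\|w^1-w^2\|^2$ is finite. It satisfies

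$$y'\le C\|\nabla w^1\|_q\,y^{1-1/q},\qquad q\ge2. \tag{8.2}$$

As in [Y2], use $\|\nabla w^1\|_q\le Cq\|\omega_0\|_q$ and choose $q=\log(1/y)$. The divergence of the stated integral then forces $y\equiv0$.

**(c)** Write $\|\cdot\|_{\mathcal B}$ for the norm of $L^p\cap BMO_F$. It does not increase under mollification and is weakly lower semicontinuous, so it suffices to estimate smooth solutions.

Let $\Lambda(t)=\int_0^t\|u_\varepsilon\|_{LL}$, where $LL$ is the log-Lipschitz seminorm, and let $D(t)=\int_0^t\|\operatorname{div}u_\varepsilon\|_{C^\theta}$. We use Hassainia's transport estimate [H, Theorem 2 and Proposition 4] and [H, Lemma 2]:

$$
\|\omega_\varepsilon(t)\|_{\mathcal B}\le C\|\omega_{0,\varepsilon}\|_{\mathcal B}\,e^{CD(t)}F(e^{C\Lambda(t)})\big(1+F(e^{C\Lambda(t)})D(t)\big),
$$

$$
\|u_\varepsilon\|_{LL}\le C\big(\|\omega_\varepsilon\|_{\mathcal B}+\|\mathbb Qu_\varepsilon\|_{C^{1+\theta}}\big).
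$$

For a large constant $C_1$, define $z(t)$ on its maximal interval $[0,T_F)$ by

$$\int_{C_1}^{z(t)}\frac{dz}{F(e^{Cz})}=C_1t,\qquad\text{and put}\qquad \Phi(t)=F(e^{Cz(t)}).$$

Suppose $\Phi(t)(t/T_\varepsilon)^{3/4}\le1$. By (a), $D\le\Phi D\lesssim1$ on $[0,t]$. As long as $\Lambda\le z$, the first estimate gives $\|\omega_\varepsilon\|_{\mathcal B}\le C_2\Phi$, with $C_2$ independent of $C_1$ and $\varepsilon$. For $C_1>C(1+C_2)$, the second estimate then gives

$$\Lambda(\tau)\le C+CC_2\int_0^\tau\Phi\ <\ C_1+C_1\int_0^\tau\Phi=z(\tau).$$

By continuity $\Lambda\le z$ on all of $[0,t]$, which proves the bound.

The assertions about $T_F$, and about $F=1+\log$, follow from the definition of $z$. The bound passes to every limit. On compact subintervals of $[0,T_F)$, the gradient $\nabla w$ is then bounded in $L^2\cap BMO$, so $\|\nabla w\|_q\lesssim q$. By (8.2) the limit is unique there. ∎

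## References

[A] S. Alinhac, Temps de vie des solutions régulières des équations d'Euler compressibles axisymétriques en dimension deux, *Invent. Math.* 111 (1993).

[BC1] H. Bahouri, J.-Y. Chemin, Équations de transport relatives à des champs de vecteurs non-lipschitziens et mécanique des fluides, *Arch. Rational Mech. Anal.* 127 (1994).

[BC2] H. Bahouri, J.-Y. Chemin, Équations d'ondes quasilinéaires et estimations de Strichartz, *Amer. J. Math.* 121 (1999).

[BCD] H. Bahouri, J.-Y. Chemin, R. Danchin, *Fourier Analysis and Nonlinear Partial Differential Equations*, Springer, 2011.

[CL] F. Colombini, N. Lerner, Hyperbolic operators with non-Lipschitz coefficients, *Duke Math. J.* 77 (1995).

[DH] A. Dutrifoy, T. Hmidi, The incompressible limit of solutions of the two-dimensional compressible Euler system with degenerating initial data, *Comm. Pure Appl. Math.* 57 (2004).

[DL] R. DiPerna, P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, *Invent. Math.* 98 (1989).

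[H] Z. Hassainia, On the 2D isentropic Euler system with unbounded initial vorticity, arXiv:1310.4710.

[HITW] J. Hunter, M. Ifrim, D. Tataru, T. K. Wong, Long time solutions for a Burgers–Hilbert equation via a modified energy method, *Proc. Amer. Math. Soc.* 143 (2015).

[HS] T. Hmidi, S. Sulaiman, Incompressible limit for the 2D isentropic Euler system with critical initial data, arXiv:1203.3871.

[HY] F. Hou, H. Yin, Long time existence of smooth solutions to 2D compressible Euler equations of Chaplygin gases with non-zero vorticity, arXiv:2102.12038.

[KT] M. Keel, T. Tao, Endpoint Strichartz estimates, *Amer. J. Math.* 120 (1998).

[LS] J. Luk, J. Speck, Shock formation in solutions to the 2D compressible Euler equations in the presence of non-zero vorticity, *Invent. Math.* 214 (2018).

[R] M. Rammaha, Formation of singularities in compressible fluids in two-space dimensions, *Proc. Amer. Math. Soc.* 107 (1989).

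[S1] T. Sideris, Formation of singularities in three-dimensional compressible fluids, *Comm. Math. Phys.* 101 (1985).

[S2] T. Sideris, Delayed singularity formation in 2D compressible flow, *Amer. J. Math.* 119 (1997).

[Sh] J. Shatah, Normal forms and quadratic nonlinear Klein–Gordon equations, *Comm. Pure Appl. Math.* 38 (1985).

[T] D. Tataru, Strichartz estimates for second order hyperbolic operators with nonsmooth coefficients III, *J. Amer. Math. Soc.* 15 (2002).

[Y1] V. Yudovich, Non-stationary flow of an ideal incompressible liquid, *USSR Comput. Math. Math. Phys.* 3 (1963).

[Y2] V. Yudovich, Uniqueness theorem for the basic nonstationary problem in the dynamics of an ideal incompressible fluid, *Math. Res. Lett.* 2 (1995).

[YZ] B. Yordanov, Q. S. Zhang, Finite time blow up for critical wave equations in high dimensions, *J. Funct. Anal.* 231 (2006).

[Z] H. Zhang, Improved local well-posedness in Sobolev spaces for two-dimensional compressible Euler equations, arXiv:2512.08581.
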